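\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\len}{\mathsf{len}}
\newcommand{\dem}{\mathsf{dem}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}

\title{The multicut gap of directed planar graphs is $\Theta(\log k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bounds on directed flow-cut gaps for sparse graph families rest on Lipschitz quasipartitions. Salmasi, Sidiropoulos and Sridhar obtained Lipschitz constant $O(1)$ for series-parallel and bounded pathwidth digraphs, and Kawarabayashi and Sidiropoulos obtained $O(\log^2 n)$ for $n$-vertex planar digraphs.

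We show that the optimal Lipschitz constant for planar digraphs is $\Theta(\log n)$, and that the gap between maximum multi-commodity flow and minimum multicut with $k$ terminal pairs is $\Theta(\log k)$. The upper bounds are algorithmic. They extend to graphs of bounded genus and to $K_5$-minor-free and $K_{3,3}$-minor-free graphs. The lower bounds hold for planar acyclic digraphs. It follows that the flow-cut gap for arbitrary concurrent demands is $O(\log k\log n)$. Finally, we show that the optimal distortion for embedding planar quasimetrics into random quasiultrametrics is $\Theta(\log^2 n)$.
\end{abstract}

\section{Introduction}

Flow-cut gaps measure how far the max-flow/min-cut theorem is from holding for several commodities. They also determine how well the natural linear programs approximate cut problems. In directed graphs these gaps can be polynomially large, so one would like to know how much a restriction on the underlying graph helps. In this paper we answer this question, up to a constant factor, for multicuts in planar digraphs.

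\subsection{Multi-commodity flow-cut gaps}

Let $G$ be an $n$-vertex digraph with edge capacities and terminal pairs $(s_1,t_1),\ldots,(s_k,t_k)$, where $k\ge2$. A \emph{multicut} is an edge set that meets every $s_i$-$t_i$ path, for all $i$. The \emph{multicut gap} is the minimum capacity of a multicut divided by the maximum total flow between the pairs. Now suppose that pair $i$ has a demand $\dem(i)$. The \emph{sparsity} of an edge set is its capacity divided by the demand that it disconnects. The \emph{non-uniform flow-cut gap} is the minimum sparsity divided by the maximum concurrent flow.

In undirected graphs the multicut gap is $\Theta(\log k)$ \cite{GVY}, and it is $O(1)$ when a fixed minor is excluded \cite{KPR,TV}. For general digraphs, Chuzhoy and Khanna \cite{CK} proved a lower bound of $\tilde\Omega(n^{1/7})$. See Bodwin and Samborska \cite{BS} for recent upper bounds.

Salmasi, Sidiropoulos and Sridhar \cite{SSS} asked whether excluding a minor also makes the directed gaps constant. For series-parallel and bounded pathwidth digraphs they constructed $O(1)$-Lipschitz quasipartitions, and deduced constant gaps for multicut and for uniform demands. For treewidth $t$, the bound $O(t\log n)$ was proved for multicut by M\'emoli, Sidiropoulos and Sridhar \cite{MSS}, and for non-uniform demands by An and Filtser \cite{AF}. For planar digraphs, Kawarabayashi and Sidiropoulos \cite{KS} proved $O(\log^2 n)$ for multicut and $O(\log^3 n)$ for non-uniform demands. Chekuri and Jain \cite{CJ} derandomized these results, extended them to node weights, and raised the question of tight gaps.

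Our upper bounds hold beyond planar graphs. For $a\ge0$, let $\cF_a$ be the family of digraphs whose underlying graph has a tree decomposition of adhesion at most $a$, in which every torso has Euler genus at most $a$ after deleting at most $a$ vertices. All planar digraphs belong to $\cF_0$. If $H$ can be drawn with at most one crossing, as $K_5$ and $K_{3,3}$ can, then all $H$-minor-free digraphs belong to a single $\cF_a$ \cite{RS93}. Below, $a$ is fixed.

\begin{theorem}\label{thm:multicut}
The worst-case multicut gap on planar digraphs, and on $\cF_a$, is $\Theta(\log k)$ as a function of $k$, and $\Theta(\log n)$ as a function of $n$. The lower bounds hold for planar acyclic digraphs.
\end{theorem}

\begin{theorem}\label{thm:nonuniform}
The non-uniform flow-cut gap on planar digraphs, and on $\cF_a$, is $O(\log k\log n)$.
\end{theorem}

\subsection{Cut problems of directed graphs}

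The Directed Multicut problem asks for a multicut of minimum capacity, and the Directed Non-Bipartite Sparsest Cut problem asks for an edge set of minimum sparsity. On planar digraphs, the approximation ratios in \cite{KS,CJ} are $O(\log^2 n)$ and $O(\log^3 n)$ respectively. We improve both.

\begin{theorem}\label{thm:approx}
On planar digraphs there are randomized polynomial-time algorithms with approximation ratio $O(\log k)$ for Directed Multicut, and $O(\log k\log n)$ for Directed Non-Bipartite Sparsest Cut. The same holds on $\cF_a$ when the tree decomposition is given.
\end{theorem}

\subsection{Quasimetric spaces and embeddings}

\paragraph{Random quasipartitions.}
Let $d$ be the shortest-path quasimetric of a digraph. Following \cite{MSS}, a \emph{quasipartition} is a reflexive and transitive relation on the vertices. It is \emph{$r$-bounded} if it contains only pairs $(u,v)$ with $d(u,v)\le r$. A random $r$-bounded quasipartition is \emph{$\beta$-Lipschitz} if it omits each pair $(u,v)$ with probability at most $\beta\, d(u,v)/r$.

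\begin{theorem}\label{thm:quasi}
For every $r>0$, every $n$-vertex digraph in $\cF_a$ has an $O(\log n)$-Lipschitz random $r$-bounded quasipartition. This is optimal, even for planar acyclic digraphs.
\end{theorem}

\paragraph{Random embeddings.}
A \emph{quasiultrametric} is a distance function $\rho$ that satisfies $\rho(u,w)\le\max\{\rho(u,v),\rho(v,w)\}$. A random quasiultrametric has \emph{distortion} $D$ if always $\rho\ge d$, and $\mathbf{E}[\rho(u,v)]\le D\,d(u,v)$ for all $u,v$. These embeddings were studied in \cite{MSS}.

\begin{theorem}\label{thm:ultra}
Every $n$-vertex digraph in $\cF_a$ embeds into a random quasiultrametric with distortion $O(\log^2 n)$. This is optimal, even for planar acyclic digraphs.
\end{theorem}

\paragraph{Techniques.}
The construction in \cite{KS} pays $O(\log n)$ at each of $O(\log n)$ levels of path separators. We pay $O(\log n)$ only a constant number of times.

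The basic case is a planar digraph in which every vertex is very close from a source and very close to a sink. There the vertices can be compared from left to right, as in planar $st$-graphs \cite{Kameda}, and we run a randomized quicksort that cuts balls around each pivot. Its analysis uses the counting of triples familiar from pivoting in tournaments \cite{ACN}. Vertices near the boundary of a ball are duplicated, as in Fineman's reachability algorithm \cite{Fineman}.

The reduction to the basic case is a random, metric analogue of the $st$-decomposition of Holm, Rotenberg and Thorup \cite{HRT}. We analyze it by counting the balls that threaten a vertex, in the spirit of Abraham et al.~\cite{AGGNT}. We also use Thorup's layering \cite{Thorup}, in the form developed in \cite{KS,CJ}.

\paragraph{Limitations.}
Our lower bounds apply to every family that contains all planar graphs. We have not obtained the matching upper bound for every excluded minor. We handle surfaces, apices and clique-sums, but not vortices. We also leave the non-uniform gap of planar digraphs between $\Omega(\log n)$ and $O(\log^2 n)$. By Theorem \ref{thm:ultra}, embeddings into quasiultrametrics cannot improve this upper bound.

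\subsection{Organization}

Section \ref{sec:nested} gives two lemmas that hold in all digraphs. Section \ref{sec:st} treats the basic case, and Section \ref{sec:rooted} treats planar digraphs with a shallow spanning out-tree. In Section \ref{sec:general} we pass to all planar digraphs and to $\cF_a$. Section \ref{sec:apps} derives the upper bounds stated above, and Section \ref{sec:lower} proves the lower bounds.

\section{Notation and preliminaries}

\paragraph{Digraphs.}
Edges have lengths $\ell(e)\ge0$, and parallel edges are allowed. We write $d$ for the shortest-path distance. Distances involving vertex sets are minima over their elements. Walks and paths are directed, except for paths in an undirected tree. Adjacency, connectivity, minors and tree decompositions refer to the underlying undirected graph. Logarithms are to base $2$, and $k\ge2$ throughout.

\paragraph{Random cuts.}
A \emph{random cut of rate $\beta$} is a random edge set that contains each edge $e$ with probability at most $\beta\,\ell(e)$. A walk \emph{survives} if it uses no cut edge. For example, choose $r$ uniformly from an interval of length $R$. The edges leaving $\{v:d(S,v)\le r\}$ then form a cut of rate $1/R$, and so do the edges entering $\{v:d(v,S)\le r\}$. Cutting all edges longer than $R$ also has rate $1/R$. When several cuts are sampled in succession, their rates add.

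A cut \emph{guards} a vertex set $Q$ \emph{in $A$ with bound $\Delta$} if every surviving walk of $G[A]$, say from $u$ to $v$, satisfies the following.
\begin{description}
\item{(G1)} If $u\in Q$, then $d(Q,v)\le\Delta$.
\item{(G2)} If $v\in Q$, then $d(u,Q)\le\Delta$.
\end{description}
Distances here are measured in $G$, and only edges of $G[A]$ need to be cut. We omit $A$ when $A=V(G)$. A cut \emph{separates} a family $\cQ$ of vertex sets \emph{with bound $\Delta$} if $d(Q,Q')\le\Delta$ whenever a surviving walk leads from $Q\in\cQ$ to $Q'\in\cQ$. Both notions are invariant under reversing all edges.

\paragraph{Splitting a path.}
Let $P$ be a path, $Q$ a vertex set, and $\tau\ge0$. We write $P^+(Q,\tau)$ for the suffix of $P$ that begins at the first vertex $p$ with $d(Q,p)\le\tau$. It is empty if there is no such vertex. The rest of $P$ is denoted by $P^-(Q,\tau)$. Thus
\begin{equation}\label{eq:split}
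d\big(Q,P^-(Q,\tau)\big)>\tau,
\qquad
d(Q,p)\le\tau+\len(P)\quad\text{for all }p\in P^+(Q,\tau).
\end{equation}

\paragraph{Root paths.}
A \emph{root path} of a rooted tree joins a vertex to the root. We use the following standard facts, all of which are algorithmic.

\begin{fact}\label{fact:root}
Let $G$ be a connected graph with a rooted spanning tree.
\begin{description}
\item{(a)} If $G$ is planar, it has a tree decomposition in which every bag is the union of at most three root paths \cite{RS84,Epp00}.
\item{(b)} If $G$ has Euler genus $g$, there are at most $2g$ root paths whose deletion leaves a planar graph \cite{Epp03}.
\item{(c)} For any tree decomposition, non-negative vertex weights, and integer $q\ge2$, there are at most $q-1$ bags whose deletion leaves components with at most a $1/q$ fraction of the weight each.
\end{description}
\end{fact}

\section{Random cuts around nested sets}\label{sec:nested}

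In this section $G$ is an arbitrary digraph. We show that a chain of sets can be guarded at a sub-logarithmic cost.

\begin{lemma}\label{lem:nested}
Let $S_1\supseteq\cdots\supseteq S_k$ be vertex sets, and let $\Delta>0$. There is a random cut of rate $O(\sqrt{\log k}/\Delta)$ that guards every $S_i$ with bound $\Delta$.
\end{lemma}

\begin{proof}
By scaling assume $\Delta=2$. By reversal it suffices to ensure (G1). Let $\delta_i(v)=d(S_i,v)$, which is non-decreasing in $i$. Take a binary search tree on $\{1,\ldots,k\}$ with $N=\lceil\log(k+1)\rceil$ levels. For each node $i$, choose $\xi_i\in(0,1]$ independently with density $2\xi$.

Every vertex $v$ descends the tree. At node $i$ it moves right if $\delta_i(v)<\xi_i$, moves left if $\delta_i(v)>2-\xi_i$, and otherwise stops. Its label is $i$ if it stops at $i$, and $i+\frac12$ if it leaves the tree between $i$ and $i+1$. We cut every edge along which the label decreases.

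A vertex of $S_i$ moves right at every node $i'\le i$, so its label exceeds $i$. A vertex $v$ whose label exceeds $i$ has stopped or moved right at some node $i'\ge i$, so $\delta_i(v)\le2$. This proves (G1).

Consider an edge $(u,v)$ of length $\ell$. We may assume $\ell\le1/\sqrt N$. At a node $i$, put $c=\delta_i(u)$ and $\alpha=\max\{0,\min\{c,2-c\}\}$. Then $u$ stops exactly when $\xi_i\le\alpha$, which has probability $\alpha^2$. Otherwise its direction depends only on $c$. So $u$ follows a deterministic branch until it stops. Let $\alpha_1,\alpha_2,\ldots$ be the values of $\alpha$ on this branch.

If the edge is cut, then at some node either $u$ moves right and $v$ does not, or $u$ stops and $v$ moves left. Since $\delta_i(v)\le c+\ell$, each of these events confines $\xi_i$ to a subinterval of $[0,\alpha+\ell]$ of length at most $\ell$. Put $\pi_j=\prod_{j'<j}(1-\alpha_{j'}^2)$. By the Cauchy--Schwarz inequality, the edge is cut with probability at most
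\[
\sum_j 4\ell(\alpha_j+\ell)\pi_j
\le 4\ell\sqrt{N\textstyle\sum_j\alpha_j^2\pi_j}+4\ell^2N
\le 8\ell\sqrt N .
\]
The last step holds because $\sum_j\alpha_j^2\pi_j$ is the probability that $u$ stops.
\end{proof}

\begin{lemma}\label{lem:path}
Let $P$ be a path of length at most $\Delta$, and let $\cQ$ be a family of at most $k$ vertex sets. There is a random cut of rate $O(\sqrt{\log k}/\Delta)$ such that every surviving walk that meets $P$ satisfies (G1) and (G2) with bound $3\Delta$, for all $Q\in\cQ$.
\end{lemma}

\begin{proof}
The prefixes $P^-(Q,\Delta)$ form a chain, and so do the suffixes $P^+(Q,\Delta)$. Guard both chains with bound $\Delta$ using Lemma \ref{lem:nested}. By (G2) and \eqref{eq:split}, no surviving walk leads from $Q$ to $P^-(Q,\Delta)$. So a surviving walk from $Q$ that meets $P$ meets $P^+(Q,\Delta)$, and it ends within distance $3\Delta$ from $Q$. A second cut, constructed in the reversed graph, gives (G2).
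\end{proof}

\section{Planar digraphs with a nearby source and sink}\label{sec:st}

In this section we prove the following.

\begin{proposition}\label{prop:st}
Let $G$ be a planar digraph, let $s\ne t$ be vertices, and let $\gamma>0$. Let $A$ be a set of vertices $v$ with $d(s,v)\le\gamma$ and $d(v,t)\le\gamma$. Let $\cQ$ be a family of at most $k$ paths, each of length at most $\gamma$. There is a random cut of rate $O(1/\gamma)$ that guards every $Q\in\cQ$ in $A$ with bound $O(\gamma\log k)$.
\end{proposition}

Until the last proof of this section, we assume that $\gamma=1$ and that $s$ and $t$ lie on a common face.

\subsection{Left and right}

By attaching two pendant edges of length zero, we may assume that $s,t\notin A$. We may also assume that $G$ has a polygonal drawing in which $s$ is the unique highest point and $t$ is the unique lowest point. For $u\in A$, fix a shortest path $R_u$ from $s$ to $u$ and a shortest path $C_u$ from $u$ to $t$. Let $L_u$ be their concatenation, which may intersect itself. Every vertex $w$ of $L_u$ has $d(w,u)\le1$ or $d(u,w)\le1$.

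Let $w$ be a point of the drawing that is not on $L_u$. As $p$ traverses $L_u$, the vector $p-w$ starts in the open upper half-plane and ends in the open lower half-plane. Hence the total angle through which it turns is non-zero. Let $\chi(u,w)\in\{+1,-1\}$ be the sign of this angle.

\begin{lemma}\label{lem:sign}
Let $u,v\in A$.
\begin{description}
\item{(a)} The function $\chi(u,\cdot)$ is constant along every walk that avoids $L_u$.
\item{(b)} If $d(u,v)>2$ and $d(v,u)>2$, then $\chi(u,v)=-\chi(v,u)$.
\end{description}
\end{lemma}

\begin{proof}
Part (a) holds because the total angle is continuous in $w$ and never zero.

For (b), parametrize $L_u$ and $L_v$ by $[-1,1]$, with $L_u(0)=u$ and $L_v(0)=v$. The hypothesis gives $R_u\cap C_v=C_u\cap R_v=\emptyset$. So the vector $L_u(\sigma)-L_v(\tau)$ is non-zero on the squares $[-1,0]\times[0,1]$ and $[0,1]\times[-1,0]$. Their union is simply connected, so this vector has a continuous argument $\theta(\sigma,\tau)$ there.

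The vector points upward on the sides $\sigma=-1$ and $\tau=1$ of the first square. It points downward on the sides $\sigma=1$ and $\tau=-1$ of the second. Therefore $\theta(-1,0)$ and $\theta(0,1)$ lie in one interval $(i\pi,(i+1)\pi)$ with $i$ even. Likewise, $\theta(1,0)$ and $\theta(0,-1)$ lie in one such interval with $i$ odd. Thus $\theta(1,0)-\theta(-1,0)$ and $\theta(0,1)-\theta(0,-1)$ have opposite signs. These signs are $\chi(u,v)$ and $\chi(v,u)$.
\end{proof}

\subsection{The algorithm}

\begin{description}
\item{\textbf{Input:}} $G$, $s$, $t$ and $A$ as above, and a set $T\subseteq A$ of at most $k$ terminals.
\item{\textbf{Output:}} A random cut.
\item{\textbf{Initialization.}} Set $R=480\log k$ and $D=\lceil10\log k\rceil$. For each $\eps\in\{+1,-1\}$, call the following procedure on $B=A$ at depth $0$.
\item{\textbf{Step 1.}} If $B\cap T=\emptyset$, return. Otherwise, if the depth is $D$, discard the entire run for this $\eps$ and restart it.
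\item{\textbf{Step 2.}} Pick a pivot $z\in B\cap T$ and a radius $r\in[R,2R]$, uniformly and independently.
\item{\textbf{Step 3.}} For each $r'\in\{r,r+4\}$, cut the edges of $G[B]$ that leave $\{w:d(z,w)\le r'\}$ or enter $\{w:d(w,z)\le r'\}$.
\item{\textbf{Step 4.}} Recurse on the two sets
\begin{align*}
B_1&=\big\{w\in B: d(z,w)>r-1,\text{ and }[\,d(w,z)\le r+4\text{ or }\chi(z,w)=\eps\,]\big\},\\
B_2&=\big\{w\in B: d(w,z)>r-1,\text{ and }[\,d(z,w)\le r+4\text{ or }\chi(z,w)=-\eps\,]\big\}.
\end{align*}
\end{description}
All distances are measured in $G$. The sign $\chi(z,w)$ is defined whenever it is needed.

\subsection{Analysis}

\begin{lemma}\label{lem:qsrate}
The cut has rate $O(1)$.
\end{lemma}

\begin{proof}
We first analyze one run without restarts. Consider a call on $B$. Write $w\prec z$ if $d(z,w)>r$, and either $d(w,z)\le r$ or $\chi(z,w)=\eps$. By Lemma \ref{lem:sign}(b), this relation is asymmetric.

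Call $w$ \emph{marginal} if $d(z,w)$ or $d(w,z)$ lies in $(r-1,r+4]$. This has probability at most $10/R$. A non-marginal $w$ belongs to $B_1$ exactly when $w\prec z$. By Lemma \ref{lem:sign}(b), it belongs to $B_2$ exactly when $z\prec w$. So only marginal vertices can belong to both sets. The expected number of calls that contain a given vertex is therefore at most $(D+1)(1+10/R)^D=O(\log k)$. Each call has rate $4/R$, so the run has rate $O(1)$.

Let $m$, $m_1$ and $m_2$ be the numbers of terminals in $B$, $B_1$ and $B_2$. Fix $r$. Among any three terminals, at most one precedes both others, and at most one follows both others. Hence the expected number of ordered pairs of non-marginal terminals that go to the same set, equal pairs included, is at most
\[
(m-1)+\frac4m\binom m3\le\frac23m^2 .
\]
Pairs that involve a marginal terminal contribute at most $40m^2/R$ in expectation. So $\mathbf{E}[m_1^2+m_2^2]\le\frac34m^2$. The probability that a call at depth $D$ contains a terminal is thus at most $(3/4)^Dk^2\le1/2$. Restarting at most doubles the rate.
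\end{proof}

\begin{lemma}\label{lem:qsbound}
Let $W$ be a surviving walk in $A$ from $u$ to $v$. Let $x,y\in A$ satisfy $d(x,u)\le1$ and $d(v,y)\le1$. If $x$ or $y$ is a terminal, then $d(x,y)\le4R+2$.
\end{lemma}

\begin{proof}
Suppose that $d(x,y)>4R+2$. If $d(y,x)>2$, let $\eps=\chi(x,y)$. Otherwise choose $\eps$ arbitrarily. Put $U=V(W)\cup\{x,y\}$. We show that, in the run for $\eps$, the inclusion $U\subseteq B$ implies $U\subseteq B_1$ or $U\subseteq B_2$. Then some call at depth $D$ contains a terminal, which is a contradiction. Let $W'$ be the walk $W$ extended by shortest paths from $x$ to $u$ and from $v$ to $y$.

\emph{Case 1: $d(z,y)>r+1$ and $d(x,z)>r+1$.} Then $d(z,v)>r$ and $d(u,z)>r$. By Step 3, every $w\in W$ has $d(z,w)>r$ and $d(w,z)>r$. On $W'$ both distances exceed $r-1$. So $W'$ avoids $L_z$, and $\chi(z,\cdot)$ is constant on it. Hence $U\subseteq B_1$ or $U\subseteq B_2$.

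\emph{Case 2: $d(z,y)\le r+1$.} We show that $U\subseteq B_2$. We have $d(x,z)>r+1$, since $d(x,y)>2r+2$. So $d(u,z)>r$, and Step 3 gives $d(w,z)>r$ for all $w\in W$. Hence $d(w,z)>r-1$ for all $w\in W'$. In particular $y\in B_2$.

If $d(z,x)\le r+3$, then $d(z,u)\le r+4$. By Step 3, all of $W$ is within distance $r+4$ from $z$, and we are done.

Suppose that $d(z,x)>r+3$. Then $d(y,x)>2$, so $\chi(x,y)=\eps$. A shortest path from $z$ to $y$ avoids $R_x$, as otherwise $d(z,x)\le r+2$. It avoids $C_x$, as otherwise $d(x,y)\le r+2$. By Lemma \ref{lem:sign}, we get $\chi(x,z)=\eps$ and $\chi(z,x)=-\eps$. So $x\in B_2$.

By Step 3, the vertices $w\in W$ with $d(z,w)>r$ form a prefix of $W$. All other vertices of $W$ are in $B_2$. If the prefix is non-empty, then $d(z,\cdot)>r-1$ on $W'$ up to the end of the prefix. This part of $W'$ therefore avoids $L_z$. It has the sign $\chi(z,x)=-\eps$, so the prefix lies in $B_2$ as well.

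\emph{Case 3: $d(x,z)\le r+1$.} This is Case 2 in the reversed graph, with $x$ and $y$ exchanged, $B_1$ and $B_2$ exchanged, and $\eps$ replaced by $-\eps$. That argument used only the two properties of $\chi$ in Lemma \ref{lem:sign}, and reversal preserves them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:st}]
Assume $A\ne\emptyset$, and let $P$ be a shortest path from $s$ to $t$. Its length is at most $2\gamma$. Lemma \ref{lem:path} with $\Delta=2\gamma\log k$ handles all walks that meet $P$.

For the other walks, slit the sphere along $P$. This doubles the edges and the inner vertices of $P$, and gives a planar digraph $G'$ in which $s$ and $t$ share a face. Distances in $G'$ are at least the corresponding distances in $G$. Let $A'$ consist of $A\setminus P$ and both copies of $P$. For $v\in A\setminus P$, take a shortest path of $G$ from $s$ to $v$, and replace its part up to its last vertex on $P$ by the appropriate copy of $P$. This shows $d_{G'}(s,v)\le3\gamma$. Symmetrically, $d_{G'}(v,t)\le3\gamma$. The same bounds clearly hold on the copies of $P$.

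For each $Q\in\cQ$ choose up to three terminals. One is the first vertex of $Q$ in $A\setminus P$. The others are the copies of the first vertex of $P$ that lies on $Q$. By the same rerouting, every $u\in Q\cap(A\setminus P)$ is within distance $3\gamma$ in $G'$ from one of them. Symmetrically, choose up to three terminals such that every such $u$ is within distance $3\gamma$ to one of them. All these terminals correspond to vertices of $Q$.

Run the algorithm on $G'$ and $A'$ with these at most $6k$ terminals, after dividing all lengths by $3\gamma$. Lemma \ref{lem:qsrate} gives the rate. Lemma \ref{lem:qsbound} gives (G1) when we take $y=v$, and (G2) when we take $x=u$.
\end{proof}

\section{Rooted planar digraphs}\label{sec:rooted}

A digraph is \emph{rooted} if it has a vertex $s$ with no incoming edges, and a spanning out-tree from $s$ whose root paths have length at most $1$. A \emph{vertical path} is a subpath of a root path that avoids $s$.

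\begin{proposition}\label{prop:rooted}
Let $\cQ$ be a family of at most $k$ vertical paths in a rooted planar digraph $G$. There is a random cut of rate $O(1)$ that separates $\cQ$ with bound $O(\log k)$.
\end{proposition}

We first carve $G$ into clusters to which Proposition \ref{prop:st} applies. A walk may visit about $\log k$ clusters, so we then add cuts that prevent its displacements in these clusters from adding up.

\subsection{Carving clusters}

Call the last vertices of the paths in $\cQ$ \emph{tips}. The algorithm removes vertices in rounds. A component of the remaining graph is \emph{live} if it contains a tip. Set $c=624$ and $b=c+3$.

\begin{description}
\item{\textbf{Step 1.}} Cut all edges longer than $1$. Remove $s$, and call $\{s\}$ a cluster.
\item{\textbf{Step 2.}} In rounds $j=1,2,\ldots$, process every live component $K$ as follows.
\begin{description}
\item{\textbf{Step 2.1.}} For each cluster adjacent to $K$, put a \emph{$K$-mark} on one of its neighbors in $K$. Choose at most $12$ vertical paths in $K$, each starting at a vertex whose parent is outside $K$, and let $\Sigma_K$ be their union. Choose them so that every component of $K\setminus\Sigma_K$ has at most half of the tips of $K$ and at most a quarter of the $K$-marks.
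\item{\textbf{Step 2.2.}} Pick $r\in[0,b]$ uniformly. With distances measured in $G[K]$, let
\[
X_K=\{v\in K:d_K(v,\Sigma_K)\le r\},\qquad X_K^+=\{v\in K:d_K(v,\Sigma_K)\le r+1\}.
\]
Cut the edges of $G[K]$ that enter $X_K$, and those that enter $X_K^+$.
\item{\textbf{Step 2.3.}} Remove $X_K$. Its components are \emph{clusters of round $j$}.
\end{description}
\end{description}

Every component of $X_K$ contains one of the chosen paths. So there are at most $12$ of them, and each is adjacent to an earlier cluster. It follows that the removed vertices always form a connected set, and that $V(G)\setminus K$ is connected. Contract this last set to a root. Parts (a) and (c) of Fact \ref{fact:root} then provide the paths of Step 2.1, with one bag for the tips and three bags for the marks.

There are at most $L=\lfloor\log k\rfloor+1$ rounds, and at most $kL$ live components in total. No surviving edge enters a cluster from a vertex that is removed later or is never removed.

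\begin{lemma}\label{lem:adjacent}
At all times, every remaining component is adjacent to at most $c$ clusters.
\end{lemma}

\begin{proof}
Let $m(K)$ be the number of clusters adjacent to $K$. It is $1$ initially, and at most $13$ after the first round. Let $K\supset K'\supset K''$ be components at three consecutive times. Each of $K\setminus K'$ and $K'\setminus K''$ has at most $12$ components.

At most $24$ clusters adjacent to $K''$ were carved from $K$ or $K'$. Every other cluster adjacent to $K''$ has a $K$-mark and a $K'$-mark. At most $m(K)/4$ have their $K$-mark in $K'$, and at most $m(K')/4$ have their $K'$-mark in $K''$. Each of the rest is adjacent to $K''$, to a component of $K\setminus K'$, and to a component of $K'\setminus K''$. Three of them with the same two components would give a $K_{3,3}$ minor. Therefore
\[
m(K'')\le\frac{m(K)+m(K')}4+24+2\cdot12^2 ,
\]
and the claim follows by induction.
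\end{proof}

\begin{lemma}\label{lem:threats}
Steps 1 and 2 have rate $O(1)$. Moreover, the expected number of sets $X_K^+$ that contain a given vertex is $O(1)$.
\end{lemma}

\begin{proof}
Fix a vertex $v$, and consider a round in which its component $K$ is processed. Put $x=d_K(v,\Sigma_K)$. A \emph{certificate} for a cluster is a path from $v$, inside the current component of $v$, to a neighbor of that cluster. Suppose that $v$ is not removed in this round. Then some new cluster gets a certificate of length less than $x-r$, namely a prefix of a shortest path to $\Sigma_K$. Also, every older certificate of length less than $x-r$ avoids $X_K$ and remains valid.

We keep a counter $i$, initially $0$. We maintain the invariant that, while $v$ remains, $i$ distinct clusters have certificates of length less than $i+1$. By Lemma \ref{lem:adjacent}, this forces $i\le c$.

Call the round \emph{dangerous} if $x\le b+i+1$. If it is not dangerous, then $x-r>i+1$. In that case $v\notin X_K^+$, the $i$ certificates remain valid, and we leave $i$ unchanged. Call a dangerous round \emph{lucky} if $v$ is removed or $x-r\in[i+1,i+2]$. After a lucky round we increase $i$ by one, and after any other dangerous round we reset $i$ to $0$. Both updates preserve the invariant.

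Given the past, a dangerous round is lucky with probability at least $1/b$. Indeed, if $x\ge i+2$, then $[x-i-2,x-i-1]\subseteq[0,b]$. Otherwise $x<b-1$, and $v$ is removed whenever $r\ge b-1$. The vertex $v$ cannot remain after $c+1$ consecutive lucky dangerous rounds. So the expected number of dangerous rounds is at most $(c+1)b^{c+1}=O(1)$.

We can have $v\in X_K^+$ only in a dangerous round. An edge $e$ with head $v$ can be cut in Step 2 only in such a round, and then with probability at most $2\ell(e)/b$.
\end{proof}

\begin{lemma}\label{lem:fence}
Let $X$ be a cluster carved from $K$, and let $H\subseteq K\setminus X$ be a connected set adjacent to $X$. There is a family $\cP(X,H)$ of at most $24$ paths in $X$, each of length at most $b+1$, with the following property. Every walk that enters $X$ from outside $K$, stays in $X$, and then enters $H$, meets one of these paths.
\end{lemma}

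\begin{proof}
Every vertex of $X$ has a path in $X$ of length at most $b+1$ to the end of one of the paths of Step 2.1. So $X$ is spanned by at most $12$ disjoint in-trees of depth at most $b+1$. Add edges to obtain an undirected spanning tree of $X$. The vertices of any path of this tree are covered by at most $24$ directed paths of the in-trees.

Let $Z$ be the minimal subtree that contains all neighbors of $H$ in $X$. If $Z$ is a single vertex, we are done. Otherwise contract $H$ to a vertex $h$. The plane graph formed by $Z$, $h$ and the edges between them is $2$-connected, since every leaf of $Z$ is adjacent to $h$. The connected set $V(G)\setminus K$ lies in one face of this graph. That face is bounded by a cycle, which consists of $h$ and a path $Z'$ of $Z$. A walk as in the statement meets $Z$ before it meets $H$, and its first vertex in $Z$ lies on $Z'$. Let $\cP(X,H)$ cover $Z'$.
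\end{proof}

\subsection{Completing the cut}

A \emph{fence} is a path of $\cP(X,H)$, where $H$ is a live component left after some round and $X\ne\{s\}$ is a cluster adjacent to $H$. There are $O(kL)$ fences, by Lemma \ref{lem:adjacent}. For a parameter $\Delta$, let
\[
\cQ^*=\cQ\cup\big\{P^-(Q,\tau),\,P^+(Q,\tau):\ P\text{ a fence},\ Q\in\cQ,\ \tau\in\{3\Delta,6\Delta\}\big\}.
\]
This family has $O(k^3)$ members, whatever the value of $\Delta$. So we can fix $\Delta=\Theta(\log k)$ such that $\Delta\ge b+1$ and Proposition \ref{prop:st}, with $\gamma=b+3$, guards $\cQ^*$ with bound $\Delta$. Set $q=\lceil\sqrt L\rceil$.

\begin{description}
\item{\textbf{Step 3.}} For every processed component $K$ and every end $t$ of one of its paths from Step 2.1, pick $r\in[b+2,b+3]$ uniformly. Let $A=\{v\in X_K^+:d(v,t)\le r\}$. Cut the edges of $G[X_K^+]$ that enter $A$. Use Proposition \ref{prop:st} to guard all members of $\cQ^*$ in $A$, cutting only edges of $G[A]$.
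\item{\textbf{Step 4.}} Let $H$ be a live component left after round $j$. If $q$ divides $j$, put $H^\circ=H$. Otherwise let $H^\circ$ be the set of vertices of $H$ that are removed by round $j+q$. For every such $H$ and every fence $P\in\cP(X,H)$, the sets
\[
S_{Q,\tau}=\{w:d(P^+(Q,\tau),w)\le\Delta\},\qquad Q\in\cQ,\ \tau\in\{3\Delta,6\Delta\},
\]
form a chain. Use Lemma \ref{lem:nested} to guard them with bound $\Delta$, but cut only those edges whose head lies in $H^\circ$.
\end{description}

Every vertex of $X_K^+$ lies in one of the sets $A$ of Step 3. A surviving walk in $X_K^+$ that ends in $A$ lies entirely in $A$. Hence all members of $\cQ^*$ are guarded with bound $\Delta$ in every $X_K^+$, and in particular in every cluster other than $\{s\}$.

\begin{proof}[Proof of Proposition \ref{prop:rooted}]
Steps 1--3 have rate $O(1)$ by Lemma \ref{lem:threats}. A vertex lies in at most $q+L/q=O(\sqrt{\log k})$ of the sets $H^\circ$. Each of them gives rise to $O(1)$ cuts of rate $O(\sqrt{\log k}/\Delta)$. So Step 4 has rate $O(1)$ as well.

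Let $W$ be a surviving walk from $Q\in\cQ$ to a vertex $v$ of $Q'\in\cQ$. Consider the first round that removes a vertex of $Q'$ at or after $v$. Let $K$ be the component that contains this part of $Q'$ at the start of that round. Then $v\in X_K^+$. No surviving edge leaves $K$, and no surviving edge of $G[K]$ enters $X_K^+$. Hence $W$ is a concatenation
\[
W_1,\ldots,W_M,W_{M+1},
\]
where consecutive parts are joined by single edges, $W_{M+1}$ lies in $X_K^+$, and $W_i$ lies in a cluster $X_i$ for $i\le M$. The rounds $j_1<\cdots<j_M$ of these clusters precede the round of $K$.

Let $w_i$ be the last vertex of $W_i$. The first vertex of $W_{M+1}$ is within distance $\Delta$ to $Q'$. This settles the case $M=0$. For $M\ge1$ we show that $d(Q,w_M)\le9\Delta$, which gives $d(Q,Q')\le11\Delta$. Since $Q$ is guarded in $X_1$, we have $d(Q,w_1)\le\Delta$. So assume $M\ge2$.

Let $2\le i\le M$, and let $j\ge j_i$ be a round that precedes the round of the next part. After round $j$, the rest of the walk lies in a single component $H$. This component contains $K$, so it is live, and it is adjacent to $X_i$. By Lemma \ref{lem:fence}, $W_i$ contains a vertex $p$ of some fence $P\in\cP(X_i,H)$. We make two observations.

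\begin{description}
\item{(A)} If $i=2$, then $p\in P^+(Q,3\Delta)$. Otherwise the first vertex of $W_2$ is within distance $\Delta$ to $P^-(Q,3\Delta)$, as this prefix is guarded in $X_2$. Then $d(Q,P^-(Q,3\Delta))\le2\Delta+1$, contrary to \eqref{eq:split}.
\item{(B)} Suppose that $p\in P^+(Q,\tau)$ for some $\tau\in\{3\Delta,6\Delta\}$. Then $w_i\in S_{Q,\tau}$, as this suffix is guarded in $X_i$. By \eqref{eq:split}, all of $S_{Q,\tau}$ is within distance $\tau+2\Delta$ from $Q$. By Step 4, the walk from $w_i$ onward stays within distance $\tau+3\Delta$ from $Q$ for as long as it continues in $H^\circ$.
\end{description}

Let $j^*$ be the least multiple of $q$ with $j^*\ge j_2$. Let $m\le M$ be the last index with $j_m\le j^*$. Apply (A) and (B) with $i=2$ and $j=j_2$. They show that $w_2$ and all vertices of $W_3,\ldots,W_m$ are within distance $6\Delta$ from $Q$. If $m=M$, we are done.

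Otherwise take $i=m$ and $j=j^*$. The corresponding vertex $p$ lies in $P^+(Q,6\Delta)$. This follows from (A) if $m=2$, and from the previous paragraph if $m>2$. Now $H^\circ=H$, so (B) gives $d(Q,w_M)\le9\Delta$.
\end{proof}

\section{Lipschitz quasipartitions of planar digraphs}\label{sec:general}

We now prove the result from which all our upper bounds follow.

\begin{theorem}\label{thm:guard}
Let $G\in\cF_a$, and let $T$ be a set of at most $k$ vertices. There is a random cut of rate $O(1)$ that guards every vertex of $T$ with bound $O(\log k)$. Equivalently, for every $\Delta>0$ there is one of rate $O(\log k)/\Delta$ with bound $\Delta$.
\end{theorem}

\subsection{From separating to guarding}

\begin{lemma}\label{lem:frames}
Let $\cV$ be a family of paths of length at most $1$ in a digraph $G$, closed under taking subpaths. Suppose that $G$ has a tree decomposition in which every bag is the union of at most six members of $\cV$, and every member of $\cV$ lies in a bag. Suppose also that, for every $m\ge2$, any $m$ members of $\cV$ can be separated at rate $O(1)$ with bound $O(\log m)$. Then any $k$ members of $\cV$ can be guarded at rate $O(1)$ with bound $O(\log k)$.
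\end{lemma}

\begin{proof}
Let $\cQ$ be the given members. By reversal it suffices to ensure (G1). Root the decomposition tree. For each $Q\in\cQ$ select a node whose bag contains $Q$, and close the selection under lowest common ancestors. At most $2k$ nodes are selected, and every component of the rest of the tree is adjacent to at most two of them. The union $Y$ of the selected bags consists of at most $12k$ members of $\cV$, which we call \emph{frames}. The neighbors of each component $K$ of $G\setminus Y$ lie on at most $12$ frames.

Separate the family formed by $\cQ$ and all prefixes $P^-(Q,\Delta)$, where $P$ is a frame and $Q\in\cQ$. This family has $O(k^2)$ members, so we can fix $\Delta=\Theta(\log k)$ such that the bound is $\Delta$. Next, for every $K$ and each of its $12$ frames $P$, guard the suffixes $P^+(Q,\Delta)$ with bound $\Delta$ using Lemma \ref{lem:nested}. In this step cut only edges whose head lies in $K$. The total rate is $O(1)$.

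Consider a surviving walk from $Q$ to a vertex $v$, and let $p$ be its last vertex in $Y$. By separation and \eqref{eq:split}, we have $p\in P^+(Q,\Delta)$ for every frame $P$ through $p$. The rest of the walk, if any, lies in one component $K$. Hence $d(Q,v)\le2\Delta+1$.
\end{proof}

\subsection{Layers}

The following construction is essentially that of \cite{Thorup,KS,CJ}. Cut and delete all edges longer than $1/4$, and treat each remaining component separately. Add a dummy root, with one edge of length zero leading to it from an arbitrary vertex. Let $U_{-1}$ consist of this root. For $i=0,1,\ldots$, until all vertices are covered, pick $r_i\in[1/2,1]$ uniformly and proceed as follows.
\begin{itemize}
\item If $i$ is even, let $U_i=\{v:d(v,U_{i-1})\le r_i\}$, and cut the edges entering $U_i$.
\item If $i$ is odd, let $U_i=\{v:d(U_{i-1},v)\le r_i\}$, and cut the edges leaving $U_i$.
\end{itemize}
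The \emph{layers} are the sets $V_i=U_i\setminus U_{i-1}$. Attach each layer to $U_{i-1}$ by a shortest-path forest. This gives a spanning tree $\cT$. Each root path of $\cT$ meets each layer in a directed path of length at most $1$. We call these paths and their subpaths \emph{vertical}. Let $G_i$ be the graph of surviving edges on $V_i\cup V_{i+1}$.

\begin{lemma}\label{lem:layers}
This cut has rate $O(1)$. Every surviving walk lies in some $G_i$ and changes layer at most once.
\end{lemma}

\begin{proof}
An odd step cuts an edge $e=(u,v)$ with conditional probability at most $2\ell(e)$. It can do so only if $0<d(U_{i-1},v)\le5/4$. Each odd step reduces this distance by at least $1/4$ or makes it zero, so at most five odd steps are relevant. Even steps are symmetric.

Let $i<j$. An edge from $V_i$ to $V_j$ leaves each of $U_i,\ldots,U_{j-1}$, and an edge from $V_j$ to $V_i$ enters each of them. So a surviving edge between distinct layers goes from an even layer to an odd layer with a consecutive index.
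\end{proof}

Each edge lies in at most two of the graphs $G_i$. It therefore suffices to guard the terminals in each $G_i$ separately.

\begin{proof}[Proof of Theorem \ref{thm:guard} for planar digraphs]
Consider a layer $V_i$. Contract the connected set $U_{i-1}$ to a vertex $s$, keep only the forest edges at $s$, and delete the later layers. If $i$ is even, reverse all edges. The result is a rooted planar digraph, and distances between vertices of $V_i$ do not use $s$. By Proposition \ref{prop:rooted}, any $m$ vertical paths of $G[V_i]$ can be separated at rate $O(1)$ with bound $O(\log m)$. By Fact \ref{fact:root}(a) and Lemma \ref{lem:frames}, they can also be guarded in $G[V_i]$ with the same parameters.

Now take $m$ vertical paths of $G_i$, and guard each in its own layer with bound $\Delta=O(\log m)$. A walk of $G_i$ changes layer at most once. So (G1) for its first part and (G2) for its second part show that the paths are separated with bound $2\Delta+1$.

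Finally, restrict the tree decomposition of Fact \ref{fact:root}(a) for $\cT$ to $G_i$. Every bag becomes a union of at most six vertical paths. Single vertices are vertical paths, so a second application of Lemma \ref{lem:frames} guards the terminals in $G_i$.
\end{proof}

\subsection{Surfaces, apices and clique-sums}

\begin{lemma}\label{lem:genus}
Theorem \ref{thm:guard} holds if $G$ has Euler genus at most $a$ after deleting at most $a$ vertices.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:path} with $\Delta=\log k$ to each of these vertices, and delete them. Form layers in the remaining graph. By Fact \ref{fact:root}(b), each $G_i$ becomes planar after deleting at most $4a$ vertical paths. Apply Lemma \ref{lem:path} to these paths, and the planar case to the rest of $G_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:guard}]
We construct a cut of rate $O(\log 2|T|)$ with bound $4$, by induction on $|T|$. Note that $\cF_a$ is closed under induced subgraphs. Choose a bag $B$ such that every component of $G\setminus B$ has at most $|T|/2$ terminals. The neighborhood $N(K)$ of such a component $K$ is a clique of size at most $a$ in the torso of $B$. For every $K$ and $x\in N(K)$, guard $x$ in $K\cup\{x\}$ with bound $1$. This has rate $O(a)$.

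Form a digraph $H$ from $G[B]$ as follows. For every $K$ and all distinct $x,y\in N(K)$, let $G_{K,x,y}$ consist of $G[K]$, the edges from $x$ to $K$, and the edges from $K$ to $y$. If the distance $\lambda$ from $x$ to $y$ in this graph is finite, add a \emph{virtual edge} $(x,y)$ of length $\lambda$. Lemma \ref{lem:genus} applies to $H$ and its subgraphs.

Whenever this virtual edge is cut, we pick $r\in[0,\lambda)$ uniformly and cut the edges leaving the ball of radius $r$ around $x$ in $G_{K,x,y}$. Every surviving walk between vertices of $B$ then projects to a surviving walk of $H$. If the virtual edges of $K$ are cut at rate $\beta$, the resulting rate on edges with an end in $K$ is at most $a^2\beta$.

Let $K_1,K_2,\ldots$ be the components that contain terminals, in non-increasing order of their number of terminals. Then $K_i$ has at most $|T|/\max\{i,2\}$ terminals. Let $p^*\ge0$ be minimal with $2^{2^{p^*}}\ge|T|$. Put
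\[
Z_{-1}=\emptyset,\qquad Z_p=\bigcup_{i\le2^{2^p}}N(K_i)\quad(0\le p\le p^*),\qquad Z_{p^*+1}=Z_{p^*}\cup(T\cap B).
\]
For each $p\ge0$, guard the vertices of $Z_p\setminus Z_{p-1}$ in the graph $H\setminus Z_{p-1}$ with bound $1$. By Lemma \ref{lem:genus}, stage $p$ has rate $O(2^p)$. Finally, recurse on every $K_i$.

Consider a surviving walk that starts or ends at a terminal. If it avoids $B$, the recursion handles it. Otherwise its projection meets some $Z_p$. For the least such $p$, the projection lies in $H\setminus Z_{p-1}$ and passes through a guarded vertex. So the distance from the first to the last vertex of the walk in $B$ is at most $2$. The distance between the ends of the walk is then at most $4$.

The stages have total rate $O(\log2|T|)$. The virtual edges of $K_i$ take part in a stage $p\ge1$ only if $i>2^{2^{p-1}}$. So, before the recursion, the edges of $K_i$ are cut at rate at most $C\log2i$, for a constant $C=C(a)$. Since $\log2i\le2\log\max\{i,2\}$, induction bounds the total rate by $2C\log2|T|$ when $C$ is large enough.
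\end{proof}

Every step above runs in expected polynomial time, given the tree decomposition. In particular, the calls in Section \ref{sec:st} have expected total size $O(n\log k)$. The sign $\chi(u,w)$ can be found by counting the signed crossings of $L_u$ with the horizontal line through $w$.

\section{Applications to directed cut problems}\label{sec:apps}

We now deduce the upper bounds of Theorems \ref{thm:multicut}--\ref{thm:ultra}.

\paragraph{Quasipartitions.}
Apply Theorem \ref{thm:guard} with $T=V(G)$ and $\Delta=r$. Reachability by surviving walks is an $r$-bounded quasipartition. It omits $(u,v)$ only if an edge of a fixed shortest path from $u$ to $v$ is cut. This has probability $O(\log n)\,d(u,v)/r$, which proves the upper bound of Theorem \ref{thm:quasi}.

\paragraph{Directed Multicut.}
Write $c(e)$ for the capacities. By LP duality, the maximum total flow equals the minimum of $\sum_e c(e)\ell(e)$ over all lengths with $d(s_i,t_i)\ge1$ for every $i$. Take optimal lengths, and guard the sources with bound $1/2$. The cut is a multicut, and its expected capacity is $O(\log k)\sum_ec(e)\ell(e)$. As there are at most $n^2$ distinct pairs, this proves both upper bounds of Theorem \ref{thm:multicut}. It also proves the first part of Theorem \ref{thm:approx}.

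\paragraph{Quasiultrametrics.}
Let $T$ be a set of at most $k$ vertices. For every integer $i$, set to zero all lengths that are at most $2^i/n$. Let $F_i$ be a cut that guards the vertices of $T$ with bound $2^i$ for the modified lengths. If a walk from $u\in T$ to $v$ avoids $F_i$, then $d(u,v)\le2^{i+1}$.

Let $w(e)=\max\{2^{i+2}:e\in F_i\}$, or $w(e)=0$ if there is no such $i$. Let $\rho(u,v)$ be the minimum, over walks from $u$ to $v$, of the largest value $w(e)$ on the walk. This is a quasiultrametric. For $u\in T$, the inequality $\rho(u,v)<2^{i+2}$ implies $d(u,v)\le2^{i+1}$. All positive finite values of $\rho$ are powers of two, so $\rho(u,v)\ge d(u,v)$. Moreover,
\[
\mathbf{E}[w(e)]\le\sum_{i:\,2^i<n\ell(e)}2^{i+2}\min\Big\{1,\frac{O(\log k)\,\ell(e)}{2^i}\Big\}=O(\log k\log n)\,\ell(e).
\]
Summing along shortest paths, with $T=V(G)$, gives the upper bound of Theorem \ref{thm:ultra}.

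\paragraph{Directed Non-Bipartite Sparsest Cut.}
We may assume that every $t_i$ is reachable from $s_i$. The maximum concurrent flow equals the minimum of $\sum_ec(e)\ell(e)$ subject to $\sum_i\dem(i)\,d(s_i,t_i)\ge1$. Take optimal lengths, let $T$ be the set of sources, and construct $w$ and $\rho$ as above.

For $\tau>0$, let $E_\tau=\{e:w(e)>\tau\}$. The capacity of $E_\tau$ integrates over $\tau$ to $\sum_ec(e)w(e)$. The demand that it disconnects integrates to $\sum_i\dem(i)\rho(s_i,t_i)\ge1$. So some $E_\tau$ has sparsity at most $\sum_ec(e)w(e)$. In expectation this is $O(\log k\log n)$ times the maximum concurrent flow.

Only polynomially many scales $i$ need to be sampled. Indeed, when $2^i$ is below every positive length, we may let $F_i$ consist of all edges of positive length. This proves Theorem \ref{thm:nonuniform} and completes the proof of Theorem \ref{thm:approx}.

\section{Lower bounds for planar acyclic digraphs}\label{sec:lower}

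We construct a grid of unit edges that is tiled by blocks of $\Theta(\log n)$ different sizes. Every multicut must contain many complete blocks of each size, and a large block is of little help with the smaller sizes.

\subsection{The construction}

Let $S\ge2$ and $N=8^{3S}$. For an integer $t>0$, let $\nu(t)$ be the largest $j$ such that $8^j$ divides $t$. The vertices are the integer points $(x,p)$ with $0<x<2N$ and $0\le p<2N$. We call $x$ the \emph{column} and $p$ the \emph{position}. A \emph{$j$-band} is a set of positions of the form $[2^{j+1}r,2^{j+1}(r+1))$, for an integer $r$. Its bottom position is even and its top position is odd. There are three kinds of edges.

\begin{description}
\item{(1)} \emph{Unit edges} $e(t,y)$ from $(2t+1,2y)$ to $(2t+1,2y+1)$, for $0\le t,y<N$.
\item{(2)} \emph{Links} from $(2t,2y-1)$ to $(2t,2y)$, for $0<t,y<N$.
\item{(3)} \emph{Wires.} Let $0<t<N$ and $x\in\{2t-1,2t\}$. Consider a $\nu(t)$-band with bottom $p_0$ and top $p_1$. For every odd $p$ in the band, there is a wire from $(x,p)$ to $(x+1,p_1)$. For every even $p$ in the band, there is a wire from $(x,p_0)$ to $(x+1,p)$.
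\end{description}

Unit edges have length $1$, and all other edges have length $0$. The digraph is acyclic, and $\log n=\Theta(S)$. Its straight-line drawing is planar. Indeed, within a band, every wire out of $p_0$ lies strictly below every wire into $p_1$.

For $0\le j<S$, the \emph{$j$-block} $(c,r)$ consists of the $16^j$ unit edges $e(t,y)$ with $\lfloor t/8^j\rfloor=c$ and $\lfloor y/2^j\rfloor=r$. The blocks form a laminar family. The \emph{successor} of this block is the $j$-block $(c+1,\,r+2^{\nu(c+1)})$, if it exists.

\begin{lemma}\label{lem:exit}
Suppose that a $j$-block $B$ has a successor $B'$. Then there is a vertex $z(B)$ with paths of length zero from the head of every edge of $B$, and to the tail of every edge of $B'$.
\end{lemma}

\begin{proof}
Between the first and the last column of a $j$-block, all wires stay within $j$-bands and preserve the parity of the position. Every odd position has an outgoing wire, and every even position has an incoming wire. So every head in $B$ reaches an odd position of its $j$-band in the last column of $B$. Likewise, every tail in $B'$ is reached from an even position of its $j$-band in the first column of $B'$.

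Let $B=(c,r)$ and $t=8^j(c+1)$. These two columns are $2t-1$ and $2t+1$. Since $\nu(t)=j+\nu(c+1)$, the $\nu(t)$-band of $B'$ lies directly above that of $B$. Let $z(B)$ be the top of the lower band in column $2t$. It receives a wire from every odd position of that band. Its link leads to the bottom of the upper band, which sends a wire to every even position of the upper band.
\end{proof}

Fix a power of two $h$ with $8^S\le h\le8^{2S}$. A \emph{$j$-chain} is a sequence of $j$-blocks $B_0,\ldots,B_{h-1}$, each the successor of the previous one, where $B_0=(c,r)$ satisfies $h\mid c$ and $r<N/2^{j+1}$. At most $h/8^i$ of the integers strictly between $c$ and $c+h$ are divisible by $8^i$. So the second index rises by at most $h\sum_{i\ge0}4^{-i}\le2h\le N/2^{j+1}$ in total, and every such $B_0$ starts a chain. There are $N^2/(2h16^j)$ chains for each $j$, and they have no block in common.

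To each $j$-chain we assign the terminal pair $(z(B_0),z(B_{h-2}))$, with demand $16^j$. Summed over all $j$, the demand is $SN^2/(2h)$.

\subsection{Analysis}

\begin{lemma}\label{lem:far}
Every terminal pair is at distance at least $h/4$.
\end{lemma}

\begin{proof}
Consider a $j$-chain. By Lemma \ref{lem:exit}, it suffices to bound the length of a path from a head in $B_0$ to a tail in $B_{h-1}$. Along such a path, the potential
\[
\phi(x,p)=\lfloor p/2^{j+1}\rfloor+(p\bmod2)
\]
increases by at least $h-2$. A unit edge increases it by $1$, and a link does not increase it. A wire with $\nu(t)\le j$ preserves it. A wire with $\nu(t)=j+i$, where $i\ge1$, increases it by at most $2^i$. The path passes at most $h/8^i$ such values of $t$, and it uses two wires at each. So its length is at least
\[
h-2-2h\sum_{i\ge1}4^{-i}=\frac h3-2\ge\frac h4 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:expensive}
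A set $F$ of unit edges disconnects a demand of at most $6|F|$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:exit}, if $F$ disconnects the pair of a chain, then $F$ contains a whole block of that chain. Charge the demand of the chain to the maximal block $B\subseteq F$ that contains this block. The maximal blocks are disjoint. So it suffices to show that an $i$-block $B$ is charged at most $6\cdot16^i$.

Let $j\le i$. The $j$-blocks $(c,r)$ in $B$ form an array with $8^{i-j}$ values of $c$ and $2^{i-j}$ values of $r$. Consider the first block that a $j$-chain has in $B$. There are $2^{i-j}$ possibilities with the smallest value of $c$. No chain starts at any other value of $c$, since $8^{i-j}$ divides $h$. So for any other $c$, the preceding block of the chain lies below $B$, which leaves at most $2^{\nu(c)}$ possibilities. The number of $j$-chains that meet $B$ is thus at most
\[
2^{i-j}+8^{i-j}\sum_{m\ge0}4^{-m}\le3\cdot8^{i-j}.
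\]
The total charge is at most $\sum_{j\le i}3\cdot8^{i-j}16^j\le6\cdot16^i$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{thm:multicut}, \ref{thm:quasi} and \ref{thm:ultra}]
By Lemma \ref{lem:expensive}, every multicut $F$ that consists of unit edges satisfies
\begin{equation}\label{eq:lower}
|F|\ge\frac{SN^2}{12h}.
\end{equation}

Give the unit edges capacity $1$, and give all other edges capacity $SN^2$. By Lemma \ref{lem:far}, the lengths scaled by $4/h$ form a fractional multicut of value $4N^2/h$. So the multicut gap is at least $S/48$. The numbers of vertices and of pairs are both $2^{O(S)}$, and Theorem \ref{thm:multicut} follows. The same instance has minimum sparsity at least $1/6$ and maximum concurrent flow at most $8/S$. This gives the lower bound on the non-uniform gap mentioned in the introduction.

Next, take a $\beta$-Lipschitz random $(h/5)$-bounded quasipartition. By transitivity and Lemma \ref{lem:far}, the edges that it omits form a multicut. Almost surely they are all unit edges, and their expected number is at most $5\beta N^2/h$. By \eqref{eq:lower}, $\beta\ge S/60$. This proves Theorem \ref{thm:quasi}.

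Finally, let $\rho$ be a random quasiultrametric of distortion $D$. Almost surely it vanishes on all edges of length zero. For $\tau\in[h/8,h/4)$, the edges with $\rho(e)>\tau$ form a multicut for the pairs defined by $h$. The digraph does not depend on $h$, and there are more than $3S$ admissible values of $h$. Integrating \eqref{eq:lower} over $\tau$ gives
\[
\sum_{e\text{ unit}}\rho(e)\ge\sum_h\frac h8\cdot\frac{SN^2}{12h}\ge\frac{S^2N^2}{32}.
\]
The left side has expectation at most $DN^2$. Hence $D\ge S^2/32$, which proves Theorem \ref{thm:ultra}.
\end{proof}

Zero lengths are not essential here. Replace them by a sufficiently small positive length. With probability at least $1/2$, the cuts considered above still consist of unit edges, so the bounds change by at most a factor of two.

\end{document}
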